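\documentclass[11pt,reqno]{amsart}

\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=3cm, a4paper]{geometry}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\les}{\lesssim}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\jb}[1]{\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title[The three-dimensional KP-I equation]{Well-posedness of the three-dimensional KP-I equation in the energy space and below}
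\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the KP-I equation on $\R^3$ is unconditionally locally well-posed in the energy space $\E^1$, and globally well-posed below the ground state. Local well-posedness holds for large data in $\E^s$, $1/2<s<2$, where $s=1/2$ is the scaling exponent. The best earlier result \cite{HSS} requires more than two derivatives in $x$.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the three-dimensional KP-I equation
\begin{equation}\label{eq:kp}
\begin{cases}
\partial_tu+\partial_x^3u-\partial_x^{-1}\Delta_yu+\partial_x(u^2)/2=0,\\
u(x,y,0)=\phi(x,y),
\end{cases}
\end{equation}
for a real function $u$ of $(x,y,t)\in\R\times\R^2\times\R$. It describes weakly nonlinear, nearly one-directional sound waves in a medium with positive dispersion.

The mass and the energy
\[
M(u)=\int_{\R^3}u^2,\qquad E(u)=\frac12\cK(u)-\frac16\int_{\R^3}u^3,\qquad\text{where }\ \cK(u)=\int_{\R^3}u_x^2+|\partial_x^{-1}\nabla_yu|^2,
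\]
are formally conserved. They lead to the scale of spaces
\[
\E^s=\Big\{\phi\in L^2(\R^3):\ \norm{\phi}_{\E^s}=\big\|(1+\xi^2+|\eta/\xi|^2)^{s/2}\,\wh\phi(\xi,\eta)\big\|_{L^2}<\infty\Big\},\qquad s\ge0 .
\]
We have $\norm{\phi}_{\E^1}^2=M(\phi)+\cK(\phi)$, so $\E^1$ is the energy space. The map $u\mapsto\lambda^2u(\lambda x,\lambda^2y,\lambda^3t)$ preserves the equation and multiplies the homogeneous $\E^s$ norm by $\lambda^{s-1/2}$. Thus the critical exponent is $s=1/2$. In particular the mass is supercritical, which is not the case in two dimensions.

On $\R^2$, the flow of KP-I is not $C^2$ in Sobolev spaces \cite{MST}. Ionescu, Kenig and Tataru \cite{IKT} nevertheless obtained global well-posedness in the energy space, using $X^{s,b}$ spaces on time intervals whose length depends on the frequency. Local well-posedness in $H^{s,0}(\R^2)$ was then proved for $s\geq1$ in \cite{GPW}, unconditionally for $s>3/4$ in \cite{GMo}, and for $s>1/2$ by Guo \cite{Guo} and by Kinoshita, Sanwal and Schippa \cite{KSS}. Much less is known on $\R^3$. Smooth local solutions are given by the energy method, see \cite{Saut}. Herr, Sanwal and Schippa \cite{HSS} carried the short-time method over to three dimensions, periodic directions included, and proved local well-posedness of \eqref{eq:kp} in anisotropic spaces with more than two $x$-derivatives. As far as we know, this is the best available result. It is more than one derivative above the energy, so the conservation laws cannot be used to continue the solutions. By contrast, for KP-II on $\R^3$, which has no three-wave resonances, the small data theory reaches the scaling exponent \cite{KL}.

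Our aim is to solve \eqref{eq:kp} in the energy space, and in fact down to the scaling exponent. By a solution on an interval $I\ni0$ we mean a real $u\in L^\infty(I;L^2)$ such that
\[
\wh u(t)=e^{it\omega}\wh\phi-\frac{i\xi}{2}\int_0^te^{i(t-t')\omega}\,\wh{u^2}(t')\,dt'\quad(t\in I),\qquad \omega(\xi,\eta)=\xi^3+\frac{|\eta|^2}{\xi}.
\]
Let $\cX(I)$ be the union over $\sigma,b>1/2$ of the Bourgain spaces $X^{\sigma,b}(I)$ built on $\E^\sigma$ (see the notations below).

\begin{theorem}\label{thm:local}
Let $1/2<s<2$ and $R>0$. There is $T=T(s,R)\in(0,1/2]$ such that the following holds on $I=[-T,T]$ for all real $\phi$ with $\norm{\phi}_{\E^s}\le R$.

(a) The problem \eqref{eq:kp} has exactly one solution $u\in\cX(I)$. It belongs to $C(I;\E^s)$ and satisfies $\norm{u}_{L^\infty_I\E^s}\le C(s)R$. Its mass is conserved, and so is its energy if $s\ge1$.

(b) The map $\phi\mapsto u$ is continuous from this ball of $\E^s$ into $C(I;\E^s)$. For $1/2<r<s$, any two of these solutions satisfy
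\begin{equation}\label{eq:lip}
\norm{u_1-u_2}_{L^\infty_I\E^r}\le C(r,s,R)\norm{\phi_1-\phi_2}_{\E^r}.
\end{equation}

(c) If $\partial_{x,y}^\alpha\phi\in\E^s$ for all $|\alpha|\le k$, then $u\in C(I;H^k(\R^3))$.

(d) If $s>5/6$, then $u$ is the only solution in $L^\infty(I;\E^s)$.
\end{theorem}

De Bouard and Saut \cite[Section 3]{dBS} showed that $\int u^3/\norm{u}_{\E^1}^3$ attains its maximum among nonzero real $u\in\E^1$. A suitable positive multiple $Q$ of a maximizer solves
\begin{equation}\label{eq:Q}
Q-\partial_x^2Q+\partial_x^{-2}\Delta_yQ=Q^2/2 .
\end{equation}
It is called a ground state, and $Q(x-t,y)$ is a solitary wave of \eqref{eq:kp}.

\begin{theorem}\label{thm:global}
Let $\phi\in\E^1$ be real and satisfy
\begin{equation}\label{eq:below}
M(\phi)E(\phi)<M(Q)E(Q),\qquad M(\phi)\cK(\phi)<M(Q)\cK(Q).
\end{equation}
Then \eqref{eq:kp} has a global solution $u\in C(\R;\E^1)\cap L^\infty(\R;\E^1)$, which conserves mass and energy and is unique in $L^\infty_{\rm loc}(\R;\E^1)$. For each $T>0$ the map $\phi\mapsto u$ is continuous into $C([-T,T];\E^1)$. If $\partial_{x,y}^\alpha\phi\in\E^1$ for all $|\alpha|\le k$, then $u\in C(\R;H^k)$.
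\end{theorem}

The bound \eqref{eq:lip} has no analogue for $s\le1/2$, see Remark \ref{rem:sharp}. We do not treat existence at the endpoint $s=1/2$, nor the behavior of the global solutions for large time.

The proof rests on two observations. The first is that three frequencies with sum zero have collinear slopes $p=\eta/\xi\in\R^2$. The resonant part of the trilinear form on $\R^3$ is therefore an average, over the lines of the $p$-plane, of the two-dimensional form estimated in \cite{IKT}. This leads to a scale-invariant dyadic bound, and then to a bilinear $X^{s,b}$ estimate on the unit time scale which loses only an arbitrarily small power of the frequency. (For a logarithmic failure of such estimates on $\R^2$, see \cite{CKS}.)

The loss comes from waves with $|\xi|\sim|p|\sim N$ that cross the low frequency part of the solution. They do so in time $1/N$, and localizing to that time scale would be too expensive. The second observation is that one can localize in space instead. We cut $\R^3$ into at most $N^\epsilon$ slabs, transverse to the motion of the wave, in each of which the low frequency part is perturbative. The flux through the walls of the slabs is controlled by a local smoothing identity from which the low frequency part drops out exactly.

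The combination of linear, bilinear and energy estimates follows the scheme of \cite{IKT,Guo}. Moving a large low frequency coefficient into the linear operator, and proving local smoothing by a positive commutator, are familiar from derivative Schr\"odinger equations \cite{BT,MMT}, and so are the norms $L^\infty_{y_1}L^2$ and $L^1_{y_1}L^2$ \cite{KPV,IK}. For part (d) we start from short time intervals, as in \cite{KT,GMo}, and lengthen them by induction. Theorem \ref{thm:global} follows from Theorem \ref{thm:local} by the variational argument of \cite{W,HR}.

\medskip

\noindent{\bf Notations.} We write $\wh f$ for the unitary Fourier transform in space and $\tilde f$ for the one in space-time. Fourier supports refer to $\wh f$.

$\bullet$ For $\zeta=(\xi,\eta)$ let $p=\eta/\xi$ and $\rho=(1+\xi^2+|p|^2)^{1/2}$. Then $\nabla\omega=(3\xi^2-|p|^2,2p)$ and $|\omega|\le\rho^3$. Since $d\zeta=\xi^2d\xi\,dp$,
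\begin{equation}\label{eq:vol}
|\{\zeta:|\xi|\le K,\ |p|\le P\}|\sim K^3P^2 .
\end{equation}
By the Hausdorff--Young inequality, $\E^s\subset L^q$ if $q\ge2$ and $s>5(\frac12-\frac1q)$. In particular $\E^1\subset L^3$.

$\bullet$ Fix a smooth nonincreasing $\psi$ with $\psi=1$ on $[0,1]$ and $\psi=0$ on $[2,\infty)$. For $N=1,2,4,\dots$ let $P_N$ have the symbol $\psi_N=\psi(\rho/N)-\psi(2\rho/N)$. Put $P_{\le\lambda}=\sum_{N\le\lambda}P_N$ and $P_{>\lambda}=1-P_{\le\lambda}$.

$\bullet$ Let $e_1,\dots,e_4$ be the vectors $(\pm1,0),(0,\pm1)$. Fix a smooth partition of unity $\vartheta_0,\dots,\vartheta_4$ in the variables $(\xi,p)\in\R^3\setminus\{0\}$, even in $\xi$ and homogeneous of degree $0$, such that $\vartheta_0=0$ where $|\xi|/2\le|p|\le4|\xi|$, and
\[
\operatorname{supp}\vartheta_j\subset\{|\xi|/4\le|p|\le8|\xi|,\ p\cdot e_j\ge|p|/2\},\qquad 1\le j\le4 .
\]
For $N\ge4$ let $P_{N,j}$ have the symbol $\psi_{N,j}=\psi_N\vartheta_j$. As a function of $(|\xi|,p)$ this symbol has Lipschitz constant $O(1/N)$. Let $\Pi_n$ be the sharp projection to $1/n\le|\xi|\le n$. The letter $\Pi$ stands for some $\Pi_n$ or for the identity. All these operators preserve real functions.

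$\bullet$ Let $\cL=\partial_t+\partial_x^3-\partial_x^{-1}\Delta_y$ and $B_v=v\partial_x+\frac12v_x$. Put $B^0_v=0$, and $B_v^j=B_v$ for $1\le j\le4$.

$\bullet$ Let $\norm{u}_{X^{s,b}}=\norm{\rho^s\jb{\tau-\omega}^b\tilde u}_{L^2}$, and let $X^{s,b}(I)$ be the space of restrictions to $I$. Time intervals are compact and have length at most $1$. We take $b=\frac12+\kappa$ with $0<\kappa<1/100$ and write
\[
X^s=X^{s,b},\qquad Y^s=X^{s,b-1},\qquad X=X^0,\qquad Y=Y^0 .
\]
Each statement below holds for all $\kappa$ that are small enough in terms of the exponents in that statement. Implicit constants may depend on these exponents and on $\kappa$, but not on $I$ or $\Pi$. The constant $C$ in an expression $N^{C\kappa}$ is absolute.

$\bullet$ We use the following standard facts (see \cite[Section 2.6]{Tao}, and recall that $1_I$ is a multiplier on $H^\beta(\R)$ for $|\beta|<1/2$). For $t_0\in I$ and $b-1\le b'\le0$,
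\begin{gather}
\norm{u}_{L^\infty_I\E^s}\les\norm{u}_{X^s(I)}\sim\norm{u(t_0)}_{\E^s}+\norm{\cL u}_{Y^s(I)},\label{eq:X1}\\
\norm{F}_{Y^s(I)}\sim\norm{1_IF}_{Y^s},\qquad\Big|\int_I\int_{\R^3}Fu\Big|\les\norm{F}_{Y(I)}\norm{u}_{X(I)},\label{eq:X2}\\
\norm{F}_{Y(I)}\les|I|^{b'+1-b}\norm{F}_{X^{0,b'}(I)}.\label{eq:X3}
\end{gather}
By \eqref{eq:X2}, the $Y^s(I)$ norm is controlled by the sum of the $Y^s$ norms over any partition of $I$ into intervals. Finally, for $0<\ell\le1$,
\begin{equation}\label{eq:X4}
\norm{u}_{X(I)}\les\ell^{-\kappa}(1+|I|/\ell)^{1/2}\sup_{J\subset I,\ |J|\le\ell}\norm{u}_{X(J)} .
\end{equation}
To see this, put $g=e^{-it\omega}\wh u$. Then $\norm{u}^2_{X(I)}$ is comparable to $\sup_I\norm{g}_2^2+\iint_{I^2}\norm{g(t)-g(t')}_2^2|t-t'|^{-1-2b}dt\,dt'$, and it suffices to split the integral at $|t-t'|=\ell/2$.

\section{Bilinear estimates}

The goal of this section is the next proposition. Part (a) is a bilinear estimate with a small loss. Parts (b) and (c) show that there is a gain once one transport term is removed. Set
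\[
c_\sigma=\tfrac1{10}\min(\sigma-\tfrac12,\,2-\sigma),\qquad c_{r,\sigma}=\min(c_r,\tfrac14(\sigma-r)).
\]

\begin{proposition}\label{prop:bil}
Let $r_0,r,\sigma\in(1/2,2)$, and let all norms be taken on $I$.

(a) For every $N$,
\begin{equation}\label{eq:bila}
\norm{P_N\partial_x(uz)}_{Y}\les|I|^\kappa N^{-r+C\kappa}\big(\norm{u}_{X^{r_0}}\norm{z}_{X^r}+\norm{u}_{X^r}\norm{z}_{X^{r_0}}\big).
\end{equation}

(b) If $N\gg1$, $0\le j\le4$ and $v=P_{\le\sqrt N}u$, then
\begin{equation}\label{eq:bilb}
\norm{P_{N,j}\partial_x(u^2/2)-B_v^jP_{N,j}u}_{Y}\les|I|^\kappa N^{-\sigma-c_\sigma}\norm{u}_{X^\sigma}^2 .
\end{equation}

(c) If $N,j,v$ are as in (b) and $r<\sigma$, then
\begin{equation}\label{eq:bilc}
\norm{P_{N,j}\partial_x(uz)-B_v^jP_{N,j}z}_{Y}\les|I|^\kappa N^{-r-c_{r,\sigma}}\norm{u}_{X^\sigma}\norm{z}_{X^r}.
\end{equation}
\end{proposition}

We begin with the geometry of a triple $\zeta_1+\zeta_2+\zeta_3=0$. Since $\sum\xi_i=0$ and $\sum\xi_ip_i=0$, there is $a\in\R^2$ with
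\begin{equation}\label{eq:a}
p_1-p_2=\xi_3a,\qquad p_2-p_3=\xi_1a,\qquad p_3-p_1=\xi_2a .
\end{equation}
Using $\sum\xi_i|p_i|^2=\sum\xi_i|p_i-p_3|^2$, we find that the resonance function is
\begin{equation}\label{eq:Omega}
\Omega=\omega(\zeta_1)+\omega(\zeta_2)+\omega(\zeta_3)=\xi_1\xi_2\xi_3\,(3-|a|^2).
\end{equation}
We divide the triples into the resonant set $\cR=\{1\le|a|<2\}$ and the sets
\[
S_1=\{|a|<1\},\qquad S_A=\{A\le|a|<2A\}\quad(A=2,4,8,\dots).
\]
These sets are invariant under permutations of the indices. On $\cR$ we put $A=1$. For a set $S$ of triples and functions $f_i\ge0$ on $\R^4$, let
\[
\cJ_S=\int_{\sum\zeta_i=0,\ \sum\tau_i=0}1_S\prod_{i=1}^3f_i(\zeta_i,\tau_i)\;d\zeta_1d\tau_1d\zeta_2d\tau_2 .
\]

We will use the following two-dimensional estimate from \cite[Section 5]{IKT}, in the form recorded in \cite[Lemma 2.2(a)]{Guo}.

\begin{lemma}[\cite{IKT}]\label{lem:IKT}
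Let $K_i>0$ and $L_i\ge1$ be dyadic, and let $h_i\in L^2(\R^3)$ be nonnegative and supported in $\{(\xi,\mu,\tau):K_i\le|\xi|<2K_i,\ |\tau-\xi^3-\mu^2/\xi|\le L_i\}$. Then
\[
(h_1*h_2*h_3)(0)\les\prod_{i=1}^3(L_i/K_i)^{1/2}\norm{h_i}_2 .
\]
\end{lemma}

Here is its three-dimensional counterpart. Bounds of the type (a) are known, see \cite{KL}. What matters for us is the dependence on $P$ in (b) and (c).

\begin{lemma}\label{lem:tri}
Let $K=K_1\le K_2\le K_3=H$ and $L_i\ge1$ be dyadic. Let $f_i\in L^2(\R^4)$ be nonnegative and supported in $\{K_i\le|\xi|<2K_i,\ |\tau-\omega|\le L_i\}$. Suppose that $|p|\le P$ on the support of $f_1$, where $P\ge K$. Put $m=\min(P,H)$ and $\Theta=\prod_iL_i^{1/2}\norm{f_i}_2$. Then

(a) $\cJ_S\les\min(K,HL_{\max}^{-1/2})\,\Theta$ for every $S$;

(b) $\cJ_\cR\les m^{1/2}H^{-1}\,\Theta$;

(c) $\cJ_{S_A}\les mH^{-3/2}A^{-1}\,\Theta$ for every $A$.
\end{lemma}

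\begin{proof}
We may assume $K_2\ge H/4$, since otherwise there are no triples. Let $c=2^{-10}$. We first make three remarks.

(i) Let $\{i,j,k\}=\{1,2,3\}$. Suppose that, for each $\zeta_k$ and each interval $U$, the set of those $\zeta_i$ which contribute to $\cJ_S$ and give $\Omega\in U$ has measure at most $\beta^2|U|$. Then
\begin{equation}\label{eq:CS}
\cJ_S\les\beta L_k^{-1/2}\Theta .
\end{equation}
Indeed, for fixed $(\zeta_k,\tau_k)$, $\Omega$ lies in an interval of length $O(\max(L_i,L_j))$, and for each $\zeta_i$ the variable $\tau_i$ lies in an interval of length $O(\min(L_i,L_j))$. So \eqref{eq:CS} is the Cauchy--Schwarz inequality. By almost orthogonality, we may first confine $\zeta_2$ to a translate of any box centered at $0$ that contains the frequencies of $f_1$.

(ii) $\Omega$ is a rational function of bounded degree. Suppose that its derivative in some coordinate direction has absolute value at least $\lambda$ on a set. Then each line in that direction meets the part of the set where $\Omega\in U$ in measure $O(|U|/\lambda)$.

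(iii) On $\cR$ or $S_A$ we may assume that $|p_1|\le P':=\min(P,cHA)$. Indeed, if $P>cHA$, we split $f_1$ according to a boundedly overlapping cover of the $p$-plane by discs of radius $cHA$. By \eqref{eq:a}, the piece with center $q$ interacts only with the part of $f_2$ where $|p-q|\le5HA$. So the pieces can be summed by Cauchy--Schwarz. Each center is moved to $0$ by a Galilean map $(\xi,\eta,\tau)\mapsto(\xi,\eta-\xi q,\tau-2q\cdot\eta+\xi|q|^2)$, which is linear and preserves measure, $\tau-\omega$ and $a$.

\smallskip

(a) For fixed $\zeta_k$ and $\xi_i$, $\Omega$ is a quadratic polynomial in $\eta_i\in\R^2$ with leading part $-\xi_k|\eta_i|^2/(\xi_i\xi_j)$. Hence $\Omega\in U$ on a set of area at most $\pi|U||\xi_i\xi_j/\xi_k|$. We may let $\xi_i$ range over a set of measure $O(K)$. So \eqref{eq:CS} gives
\begin{equation}\label{eq:crude}
\cJ_S\les\min\big(HL_1^{-1/2},\,KL_2^{-1/2},\,KL_3^{-1/2}\big)\Theta ,
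\end{equation}
which implies (a).

\smallskip

(b) Write the lines of the $p$-plane as $\ell=\{re+qe^\perp:r\in\R\}$ with $e=(\cos\theta,\sin\theta)$, $\theta\in[0,\pi)$ and $q\in\R$. Put $d\ell=dq\,d\theta$. If $p_1,p_2$ have coordinates $r_1,r_2$ on the line through them, then polar coordinates for $p_1-p_2$ give the Blaschke--Petkantschin formula
\begin{equation}\label{eq:BP}
dp_1\,dp_2=|r_1-r_2|\,dr_1\,dr_2\,d\ell .
\end{equation}
By \eqref{eq:a}, $p_3$ lies on the same line and $|r_1-r_2|=|\xi_3||a|$. With $\mu_i=\xi_ir_i$ we have $\sum\mu_i=0$ and
\[
d\eta_1\,d\eta_2=\xi_1^2\xi_2^2\,dp_1\,dp_2=|\xi_1\xi_2\xi_3|\,|a|\,d\mu_1\,d\mu_2\,d\ell .
\]
The functions $f_i^\ell(\xi,\mu,\tau)=f_i(\xi,\mu e+\xi qe^\perp,\tau+\xi q^2)$ have the supports required in Lemma \ref{lem:IKT}. Let
\[
g_i(p)=\iint f_i(\xi,\xi p,\tau)^2\,\xi^2\,d\xi\,d\tau,\qquad G_i(\ell)=\int_\ell g_i .
\]
Then $\int g_i=\norm{f_i}_2^2$ and $K_i\norm{f_i^\ell}_2^2\le G_i(\ell)$. Since $|a|<2$ on $\cR$, Lemma \ref{lem:IKT} gives
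\begin{equation}\label{eq:lines}
\cJ_\cR\les K_1K_2K_3\int(f_1^\ell*f_2^\ell*f_3^\ell)(0)\,d\ell\les(L_1L_2L_3)^{1/2}\int(G_1G_2G_3)^{1/2}\,d\ell .
\end{equation}
By (iii) we may take $g_1$ supported in $|p|\le P'\le cH$. Since $|a|\ge1$ on $\cR$, we may then take $g_2,g_3$ supported in $|p|\ge H/5$. By \eqref{eq:BP},
\[
\int G_1G_2\,d\ell=\iint\frac{g_1(p)g_2(p')}{|p-p'|}\,dp\,dp'\les H^{-1}\norm{f_1}_2^2\norm{f_2}_2^2 .
\]
From a point with $|p|\ge H/5$, the disc $|p|\le P'$ is seen under an angle $O(m/H)$. Therefore
\[
\int_{\{G_1\ne0\}}G_3\,d\ell\les mH^{-1}\norm{f_3}_2^2 .
\]
Now (b) follows from \eqref{eq:lines} by Cauchy--Schwarz.

\smallskip

(c) By \eqref{eq:Omega} we may assume $L_{\max}\gtrsim KH^2A^2$. If $K>cH$, then $m\sim H$ and (a) suffices. So let $K\le cH$. Then $\xi_2,\xi_3$ have opposite signs, and $|\xi_2/\xi_3|$ is within $2c$ of $1$.

Suppose that $L_1=L_{\max}$. By (iii) and (i) we may assume that $|p_1|\le P'$ and that $\zeta_2$ lies in a box with sides comparable to $K,KP',KP'$. With $\zeta_1$ and $\eta_2$ fixed, \eqref{eq:a} gives
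\[
\partial_{\xi_2}\Omega=3(\xi_2^2-\xi_3^2)-(|p_2|^2-|p_3|^2)=-\xi_1\big[(\xi_2-\xi_3)(3+|a|^2)+2a\cdot p_1\big].
\]
The first term in the bracket has absolute value at least $HA^2$, and the second at most $4cHA^2$. So $|\partial_{\xi_2}\Omega|\gtrsim KHA^2$. By (ii), \eqref{eq:CS} holds with $k=1$ and
\[
\beta^2\sim\frac{(KP')^2}{KHA^2}\le\frac{Km^2}{H}.
\]
This proves (c) in this case.

Suppose that $L_3=L_{\max}$; the case $L_2=L_{\max}$ is the same. If $P>cH$, then $m\sim H$ and \eqref{eq:crude} suffices. Let $P\le cH$ and fix $\zeta_3$. The variable $\zeta_1$ lies in a box with sides comparable to $K,KP,KP$. If $A\ge2$, then $|\nabla_{\eta_1}\Omega|=2|p_1-p_2|\gtrsim H$, and (ii) gives $\beta^2\les K^2P/H$. If $A=1$, then $|p_2|\le P+|\xi_3|\le1.1|\xi_2|$, so
\[
|\partial_{\xi_1}\Omega|=\big|3\xi_1^2-|p_1|^2-3\xi_2^2+|p_2|^2\big|\gtrsim H^2,
\]
and (ii) gives $\beta^2\les K^2P^2/H^2$. Since $K\le P=m$, we have $\beta^2\les Km^2/H$ in both cases, and (c) follows.
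\end{proof}

For a symbol $\fm(\zeta_1,\zeta_2)$, let $T_\fm(u_1,u_2)$ be the function whose Fourier transform at $\zeta$ is $(2\pi)^{-3/2}\int_{\zeta_1+\zeta_2=\zeta}\fm\,\wh u_1(\zeta_1)\wh u_2(\zeta_2)$. We keep the notation $\zeta_3=-\zeta_1-\zeta_2$.

\begin{proposition}[Dyadic estimates]\label{prop:dyadic}
Let $u_i$ have Fourier support in $N_i/2\le\rho\le2N_i$ for $i=1,2$, and put $N_{12}=\max(N_1,N_2)$. Then
\[
\norm{P_{N_3}T_\fm(u_1,u_2)}_{Y(I)}\les|I|^\kappa N_{\max}^{C\kappa}N_{\min}^{1/2}\,\gamma\,\norm{u_1}_{X(I)}\norm{u_2}_{X(I)}
\]
in each of the following cases.

(a) $|\fm|\les|\xi_3|$ and $\gamma=\min\big(N_3/N_{12},(N_{12}/N_3)^2\big)$.

(b) $N_1\le N_3/16$, $|\fm|\les N_1+|\xi_3|1_{\cR^c}$ and $\gamma=(N_1/N_3)^{1/2}$.
\end{proposition}

\begin{proof}
By \eqref{eq:X3} and duality, it suffices to show that
\begin{equation}\label{eq:dual}
\cJ^{\fm}:=\int_{\sum\zeta_i=0,\ \sum\tau_i=0}|\fm|\,f_1f_2f_3\les N_{\max}^{C\kappa}N_{\min}^{1/2}\gamma\prod_{i=1}^3\norm{\jb{\tau-\omega}^{\frac12-2\kappa}f_i}_2
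\end{equation}
for $f_i\ge0$ supported in $N_i/2\le\rho\le2N_i$. Decompose each $f_i$ dyadically in $|\xi|$ and in the modulation. Lemma \ref{lem:tri} applies to each triple of pieces after a permutation, with $P=2N_i$ for the index $i$ that has the smallest $K_i$. The other two frequencies have $|\xi|\sim H$. Hence $m\les N_{\min}$. With $D=HA$ we obtain
\begin{equation}\label{eq:D}
\cJ_\cR,\ \cJ_{S_A}\les N_{\min}^{1/2}D^{-1}\Theta,\qquad H\cJ_{S_A}\les N_{\min}D^{-1/2}\Theta .
\end{equation}
We claim that, for each triple of pieces,
\begin{equation}\label{eq:piece}
\cJ^\fm\les N_{\min}^{1/2}\gamma\,\Theta .
\end{equation}
If $N_{\max}<16N_{\min}$, then we are in case (a) and $\gamma\sim1$. Since $|\xi_3|/D\les1/A$, we can sum \eqref{eq:D} in $A$. Now let $N_{\max}\ge16N_{\min}$. By \eqref{eq:a}, $|\rho_i-\rho_j|\les D\les N_{\max}$. So $D\sim N_{\max}$, and only $O(1)$ values of $A$ occur. In case (b), \eqref{eq:piece} follows at once from \eqref{eq:D}. In case (a) we use in addition that $|\xi_3|\les N_3$ and
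\[
|\xi_3|N_3\les|\xi_3|+\xi_3^2+|\eta_3|\les N_{12}^2,
\]
which give $|\xi_3|/D\les\gamma$. This proves the claim.

Lemma \ref{lem:tri}(a) also gives $\cJ^\fm\les N_{\max}(KH)^{1/2}L_{\max}^{-1/4}\Theta$. Take the geometric mean of this bound and \eqref{eq:piece}, with weights $36\kappa$ and $1-36\kappa$. Since $\gamma\ge N_{\max}^{-2}$, we get
\[
\cJ^\fm\les N_{\max}^{C\kappa}N_{\min}^{1/2}\gamma\,(KH)^{18\kappa}(L_1L_2L_3)^{-3\kappa}\,\Theta .
\]
Summing over the $L_i$ and over $K\le H\les N_{\max}$ yields \eqref{eq:dual}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bil}]
(a) We apply Proposition \ref{prop:dyadic}(a) to $P_{N_1}u$ and $P_{N_2}z$. By symmetry we may restrict to $N_1\le N_2$. Then it is enough to note that $\sum N_1^{1/2-r_0}\les1$ and
\[
\sum_{N_2}\max(N,N_2)^{C\kappa}\min\big(N/N_2,(N_2/N)^2\big)N_2^{-r}\les N^{-r+C\kappa}.
\]

For (b) and (c) we first show that, for every $r\in(1/2,2)$,
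\begin{equation}\label{eq:comm}
\norm{P_{N,j}\partial_x(vz)-B^j_vP_{N,j}z}_Y\les|I|^\kappa N^{-r-c_r}\norm{u}_{X^r}\norm{z}_{X^r}.
\end{equation}
The function on the left is $T_\fm(v,z)$, where $\fm=-i\xi_3\psi_{N,0}(\zeta_3)$ if $j=0$, and
\[
\fm=-i\xi_3\big(\psi_{N,j}(\zeta_3)-\psi_{N,j}(\zeta_2)\big)+\tfrac i2\xi_1\psi_{N,j}(\zeta_2)\qquad\text{if }j\ge1 .
\]
Here $\rho_1\le2\sqrt N$. For $j\ge1$ we have $|\xi|\sim N$ on the support of $\psi_{N,j}$. So in all cases $\fm$ vanishes unless $\rho_3\sim N$. Consider such a triple in $\cR$. By \eqref{eq:a},
\[
|\xi_3|-O(\sqrt N)\le|p_3|\le2|\xi_3|+O(\sqrt N),\qquad\big||\xi_2|-|\xi_3|\big|+|p_2-p_3|\le3|\xi_1| .
\]
The first relation gives $\vartheta_0=0$ at $\zeta_3$, so $\fm=0$ if $j=0$. The second gives $|\fm|\les|\xi_1|$ if $j\ge1$. Thus Proposition \ref{prop:dyadic}(b) applies to $P_{N_1}u$ and $P_{N_2}z$ for $N_1\le\sqrt N$, with $\gamma\les N^{-1/4}$. If $N_{12}\le N/8$, then $\psi_{N,j}(\zeta_2)=0$, and Proposition \ref{prop:dyadic}(a) applies too, with $\gamma\les(N_{12}/N)^2$. Taking a geometric mean, we can always use
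\[
\gamma\les\min(1,N_{12}/N)^r\,N^{-(2-r)/8}.
\]
Since $N_{\min}^{1/2}(N_1N_2)^{-r}\le\min(N_1,N_2)^{1/2-r}N_{12}^{-r}$, summation in $N_1,N_2$ gives \eqref{eq:comm}.

Part (c) follows from \eqref{eq:comm} and from \eqref{eq:bila} with $r_0=r$ applied to $(u-v)z$, because $\norm{u-v}_{X^r}\les N^{-(\sigma-r)/2}\norm{u}_{X^\sigma}$.

For (b), write $u^2/2=vu+(u-v)^2/2-v^2/2$. The first term is handled by \eqref{eq:comm} with $r=\sigma$. For the second, \eqref{eq:bila} with $r=\sigma$ and $r_0=\frac12(\sigma+\frac12)$ gives the factor $N^{-\sigma-(\sigma-1/2)/4+C\kappa}$. For the third, take $r_0=\sigma$ and $r=\frac12(\sigma+2)$ in \eqref{eq:bila}. Since $\norm{v}_{X^r}\les N^{(r-\sigma)/2}\norm{u}_{X^\sigma}$, this gives the factor $N^{-\sigma-(2-\sigma)/4+C\kappa}$.
\end{proof}

\section{Linear estimates with a large coefficient}

We now treat the transport term that was removed in Proposition \ref{prop:bil}. The coefficient need not be small and the time interval need not be short.

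\begin{proposition}\label{prop:lin}
Let $\sigma>1/2$ and $0<\epsilon<1$, and let $\kappa$ be small in terms of $\sigma$ and $\epsilon$. For every $\Lambda\ge1$ there is $N_0$ with the following property. Let $N\ge N_0$ and $0\le j\le4$. Let $v$ be real, with Fourier support in $\rho\le2\sqrt N$ and $\norm{v}_{X^\sigma(I)}\le\Lambda$. Let $w=\Pi w\in X(I)$ be real, with Fourier support in $\operatorname{supp}\psi_{N,j}$, and suppose that
\begin{equation}\label{eq:para}
\cL w+\Pi B_v^jw=G\in L^2(\R^3\times I).
\end{equation}
Then, for $t_0\in I$ and with a constant independent of $\Lambda$,
\begin{equation}\label{eq:lin}
N^{-\epsilon}\norm{w}_{X(I)}+\norm{w}_{L^\infty_IL^2}\les\norm{w(t_0)}_2+N^\epsilon\norm{G}_{Y(I)} .
\end{equation}
\end{proposition}

For $j=0$ this follows from \eqref{eq:X1}. For $j\ge1$ we may rotate in $y$ so that $e_j=(1,0)$. In this section only, the subscripts on $y,\eta,p$ denote components. In the norms $L^q_{y_1}L^2$ and $L^1_{y_1}L^\infty$, the inner norm is taken over $(x,y_2,t)\in\R^2\times I$. Let
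\[
\Gamma^k=\{|\xi|\ge2^{-k}N,\ p_1\ge2^{-k}N,\ \rho\le2^kN\},
\]
so that $\operatorname{supp}\psi_{N,j}\subset\Gamma^5$. Fix an absolute constant $c_0>0$ such that
\begin{equation}\label{eq:Gamma}
\Gamma^k+\{|\xi|\le c_0N,\ |\eta|\le c_0N^2\}\subset\Gamma^{k+1},\qquad k=5,6,7,
\end{equation}
and put $\lambda=c_0N^2/2$. Fix a real even Schwartz function $g$ on $\R$ with $g(0)\ne0$, $\int g^2=1$ and $\operatorname{supp}\wh g\subset[-\frac12,\frac12]$. For $K>0$ put $\varphi_K(y_1)=Kg(Ky_1)^2$.

\begin{lemma}\label{lem:mult}
Let $w$ and $F$ have Fourier support in $\Gamma^6$.

(a) We have $\norm{F}_{Y(I)}\les N^{-1/2+3\kappa}\norm{F}_{L^1_{y_1}L^2}$.

(b) Let $U\subset\R$ be an interval, possibly unbounded, and $\Phi(y_1)=1_U*\varphi_\lambda$. Then
\[
\norm{\Phi w}_{X(I)}\les N^{3\kappa}\norm{w}_{X(I)},\qquad\norm{\Phi F}_{Y(I)}\les N^{3\kappa}\norm{F}_{Y(I)} .
\]
\end{lemma}

\begin{proof}
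It suffices to work on the whole time axis. For fixed $(\xi,\eta_2)$, the section of $\Gamma^7$ is an interval in $\eta_1$, on which $\partial_{\eta_1}\omega=2p_1\sim N$ and $|\omega|\les N^3$. Hence, uniformly in $\tau$,
\begin{equation}\label{eq:sections}
\int_{\Gamma^7}\jb{\tau-\omega}^{2b-2}d\eta_1\les N^{-1+6\kappa},\qquad\int_{\Gamma^7}\jb{\tau-\omega}^{-2b}d\eta_1\les N^{-1}.
\end{equation}
Part (a) follows from the first bound, since $\norm{\tilde F}_{L^2_{\xi,\eta_2,\tau}L^\infty_{\eta_1}}\les\norm{F}_{L^1_{y_1}L^2}$ by Minkowski's inequality.

We prove the first inequality of (b) for $w$ with Fourier support in $\Gamma^7$. We use only that $\norm{\Phi}_\infty+\norm{\Phi'}_1\les1$ and $\operatorname{supp}\wh\Phi\subset[-2\lambda,2\lambda]$. Approximating $\Phi$ by $\Phi(y_1)g(\delta y_1)/g(0)$ with $\delta\to0$, we may assume that $\Phi\in L^1$. We have $|\wh\Phi(\mu)|\les|\mu|^{-1}$. Let $W$ be the multiplier with symbol $\jb{\tau-\omega}^b$. If $\eta_1$ is changed by $\mu$, where $|\mu|\le2\lambda$, starting from $\Gamma^7$, then this symbol changes by $O((N|\mu|)^b)$. So the space-time Fourier transform of $[W,\Phi]w$ is dominated by the convolution in $\eta_1$ of $|\tilde w|$ with $N^b|\mu|^{b-1}1_{|\mu|\le2\lambda}$. This kernel has $L^2$ norm $O(N^{b+2\kappa})$. By Young's inequality and \eqref{eq:sections},
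\[
\norm{[W,\Phi]w}_2\les N^{b+2\kappa}\norm{\tilde w}_{L^2_{\xi,\eta_2,\tau}L^1_{\eta_1}}\les N^{3\kappa}\norm{w}_X .
\]
As $\norm{\Phi Ww}_2\les\norm{w}_X$, the first inequality follows. By interpolation with $L^2$, the operator $\Phi1_{\Gamma^7}(D)$ has norm $O(N^{3\kappa})$ on $X^{0,1-b}$. Its adjoint has the same norm on $Y$, and it maps $F$ to $\Phi F$ by \eqref{eq:Gamma}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lin}]
By \eqref{eq:para} and \eqref{eq:Gamma}, $G$ has Fourier support in $\Gamma^6$. Also $w\in H^1(I;H^k(\R^3))$ for every $k$, which justifies the computations below. Put
\[
Z^2=\norm{w(t_0)}_2^2+N^{3\kappa}\norm{w}_{X(I)}\norm{G}_{Y(I)} .
\]

\emph{Step 1: energy and local smoothing.} Let $\Phi(y_1)$ be real and smooth, and bounded together with its derivatives. The projection $\Pi$ is self-adjoint and commutes with $\Phi$, and $\Pi w=w$. Hence
\[
\int\Phi w\,\Pi B_vw=\frac12\int\partial_x(\Phi vw^2)=0 .
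\]
So multiplying \eqref{eq:para} by $\Phi w$ gives an identity in which $v$ does not appear:
\begin{equation}\label{eq:flux}
\frac12\frac{d}{dt}\int\Phi w^2+\int\Phi'\,w\,\partial_x^{-1}\partial_{y_1}w=\int\Phi wG .
\end{equation}
With $\Phi=1$ and \eqref{eq:X2} we obtain
\begin{equation}\label{eq:energy}
\norm{w}_{L^\infty_IL^2}^2\les\norm{w(t_0)}_2^2+\norm{w}_{X(I)}\norm{G}_{Y(I)} .
\end{equation}
Next take $\Phi=1_{[y_*,\infty)}*\varphi_\lambda$. Then $\Phi'=h^2$ with $h=\lambda^{1/2}g(\lambda(y_1-y_*))$, and $hw$ has Fourier support in $\Gamma^6$. The symbol of $\partial_x^{-1}\partial_{y_1}$ is $p_1$, and $\int w\,\partial_x^{-1}w\,dx=0$. Therefore
\[
\int h^2w\,\partial_x^{-1}\partial_{y_1}w=\int hw\,\partial_x^{-1}\partial_{y_1}(hw)\gtrsim N\norm{hw}_2^2 .
\]
We integrate \eqref{eq:flux} over $I$ and use \eqref{eq:energy} and Lemma \ref{lem:mult}(b). This gives $N\norm{hw}^2_{L^2(\R^3\times I)}\les Z^2$, uniformly in $y_*$. So the averages of $\norm{w}^2_{L^2_{x,y_2,t}}$ over $y_1$-intervals of length $N^{-2}$ are $O(Z^2/N)$. Since $|\eta_1|\les N^2$ on $\Gamma^5$, $w$ is reproduced by convolution in $y_1$ with a Schwartz kernel at scale $N^{-2}$. It follows that $\norm{w}_{L^\infty_{y_1}L^2}\les N^{-1/2}Z$. By Bernstein's inequality in $y_1$ and Plancherel's theorem in $x$,
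\begin{equation}\label{eq:smooth}
N\norm{w}_{L^\infty_{y_1}L^2}+\norm{\partial_xw}_{L^\infty_{y_1}L^2}+\norm{\partial_x^{-1}\partial_{y_1}w}_{L^\infty_{y_1}L^2}+N^2\norm{\partial_x^{-1}w}_{L^\infty_{y_1}L^2}\les N^{1/2}Z .
\end{equation}

\emph{Step 2: the slabs.} Extend $v$ to all times as a real function with Fourier support in $\rho\le2\sqrt N$ and $\norm{v}_{X^\sigma}\le2\Lambda$. Let $M\sim N^{\epsilon/30}$ be dyadic, and put $v^0=P_{\le M}v$ and $v^1=v-v^0$. Then
\begin{equation}\label{eq:v1}
\norm{v^1}_{X^{1/2}}\les\Lambda M^{1/2-\sigma}.
\end{equation}
For $K\in2^\Z$ with $K\le2M$, let $v_K$ be the sharp projection of $v^0$ to $K\le|\xi|<2K$. Define
\[
d_K(y_1)=\norm{v_K(\cdot,y_1,\cdot,\cdot)}^2_{H^b_tL^2_{x,y_2}},\qquad d=\sum_K\varphi_K*d_K .
\]
Where $\rho\les M$, the weights $\jb{\tau}^b$ and $\jb{\tau-\omega}^b$ differ by a factor $O(M^2)$. Hence $\int d=\norm{v^0}^2_{H^b_tL^2}\les\Lambda^2M^4$. We partition $\R$ into $M^{10}$ intervals $U_k$ such that
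\[
\int_{U_k}d\les\Lambda^2M^{-6}.
\]
Define
\[
\chi_k=1_{U_k}*\varphi_\lambda,\qquad V_k=\sum_K(1_{U_k}*\varphi_K)\,v_K,\qquad r_k=\chi_k\,(v^0-V_k).
\]
Note that $0\le\chi_k\le1$ and $\sum_k\chi_k=1$. In $V_k$, the cutoff that multiplies $v_K$ has frequencies $|\eta_1|\le K$, so it changes slopes by at most $1$. Thus $V_k$ has Fourier support in $\rho\les M$. The summands of $V_k$ have disjoint supports in $\xi$, and $0\le1_{U_k}*\varphi_K\le1$. Therefore
\begin{equation}\label{eq:Vk}
\norm{V_k}_{X^{1/2}}^2\les M^5\sum_K\int(1_{U_k}*\varphi_K)\,d_K\,dy_1=M^5\int_{U_k}d\les\Lambda^2M^{-1}.
\end{equation}
The remainder $r_k$ is concentrated near the endpoints of $U_k$. Indeed, $\norm{1_U-1_U*\varphi_K}_1\les K^{-1}$ for every interval $U$ and every $K>0$. Hence $\norm{\chi_k(1-1_{U_k}*\varphi_K)}_1\les K^{-1}$ for $K\le2M$. By \eqref{eq:vol}, $\norm{v_K}_\infty+K^{-1}\norm{\partial_xv_K}_\infty\les\Lambda K^{3/2}M$. Thus
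\begin{equation}\label{eq:rk}
\norm{r_k}_{L^1_{y_1}L^\infty}+\norm{\partial_xr_k}_{L^1_{y_1}L^\infty}\les\Lambda M^2\sum_{K\le2M}K^{1/2}\les\Lambda M^3 .
\end{equation}

\emph{Step 3: the estimate in one slab.} Let $w_k=\chi_kw$. Since $\chi_k$ commutes with $\Pi$ and $B_v$,
\[
\cL w_k=-\Pi B_{v^1+V_k}w_k+\chi_kG-F_k,\qquad F_k=\Pi B_{r_k}w+2\chi_k'\,\partial_x^{-1}\partial_{y_1}w+\chi_k''\,\partial_x^{-1}w .
\]
For large $N$, both $w_k$ and $F_k$ have Fourier support in $\Gamma^6$. We have $\norm{\chi_k'}_1\les1$ and $\norm{\chi_k''}_1\les N^2$. So \eqref{eq:smooth} and \eqref{eq:rk} give $\norm{F_k}_{L^1_{y_1}L^2}\les\Lambda M^3N^{1/2}Z$. By Lemma \ref{lem:mult},
\[
\norm{\chi_kG-F_k}_{Y(I)}\les N^{3\kappa}\big(\norm{G}_{Y(I)}+\Lambda M^3Z\big).
\]
To the remaining term we apply Proposition \ref{prop:dyadic}(a), with $N_1\les\sqrt N$ and $N_2\sim N_3\sim|\xi_3|\sim N$. Using \eqref{eq:v1} and \eqref{eq:Vk}, we get
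\[
\norm{B_{v^1+V_k}w_k}_{Y(I)}\les N^{C\kappa}\Lambda\,(M^{1/2-\sigma}+M^{-1/2})\norm{w_k}_{X(I)} .
\]
If $\kappa$ is small in terms of $\sigma$ and $\epsilon$, then the coefficient on the right tends to $0$ as $N\to\infty$, and $N^{3\kappa}\les M^{1/2}$. So for $N\ge N_0$ this term can be absorbed in \eqref{eq:X1}, and
\[
\norm{w_k}_{X(I)}\le M^4\big(Z+\norm{G}_{Y(I)}\big).
\]
Summing in $k$ gives $\norm{w}_{X(I)}\le M^{14}(Z+\norm{G}_{Y(I)})$. We insert the definition of $Z$ and absorb $\norm{w}_{X(I)}$ by Young's inequality. The result is
\[
\norm{w}_{X(I)}\les M^{30}\big(\norm{w(t_0)}_2+\norm{G}_{Y(I)}\big).
\]
Since $M^{30}\sim N^\epsilon$, this and \eqref{eq:energy} imply \eqref{eq:lin}.
\end{proof}

\section{Proof of Theorem \ref{thm:local}}

We approximate \eqref{eq:kp} by
\begin{equation}\label{eq:trunc}
\cL u_n+\Pi_n\partial_x(u_n^2)/2=0,\qquad u_n(0)=\Pi_nP_{\le n}\phi .
\end{equation}
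This problem is semilinear. Bernstein's inequality in $x$, Minkowski's inequality and the $L^4$ Strichartz estimate for the Schr\"odinger equation on $\R^2_y$ give $\norm{e^{it\omega(D)}\Pi_nf}_{L^4(\R^4)}\le C_n\norm{f}_2$. Also $\norm{\Pi_n\partial_x(uz)}_{L^1_IL^2}\le n|I|^{1/2}\norm{u}_{L^4}\norm{z}_{L^4}$. So the contraction principle yields a solution $u_n=\Pi_nu_n$ that stays in every $H^k$, for a time that depends only on $n$ and $\norm{\phi}_2$. The equation reads $\partial_tu_n=\Pi_n\partial_xE'(u_n)$, and it conserves $M$ and $E$. Hence $u_n$ is global.

The theorem will follow from three propositions. The first is an a priori bound.

\begin{proposition}\label{prop:apriori}
Let $1/2<\sigma<s<2$ be such that $\delta:=s-\sigma\le c_\sigma/3$, and let $\norm{\phi}_{\E^s}\le R$. There is $T>0$, independent of $n$ and $\phi$, such that on $I=[-T,T]$
\begin{gather}
\norm{u_n}_{X^\sigma(I)}+\norm{u_n}_{L^\infty_I\E^s}\les R,\label{eq:ap}\\
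\norm{P_{>N}u_n}_{L^\infty_I\E^s}\les\norm{P_{>N/4}\phi}_{\E^s}+RN^{-\delta}\qquad\text{for all }N.\label{eq:tail}
\end{gather}
\end{proposition}

The second concerns the equation for differences of solutions.

\begin{proposition}\label{prop:diff}
Let $1/2<r<\sigma<2$. There is $r'\in(1/2,r)$ with the following property. Let $u$ and $z=\Pi z$ be real elements of $X^\sigma(I)$ with $\norm{u}_{X^\sigma(I)}\le\Lambda$. Suppose that
\[
\cL z+\Pi\partial_x(uz)=F,
\]
where $P_NF\in L^2(\R^3\times I)$ for every $N$. Then for $t_0\in I$
\[
\norm{z}_{X^{r'}(I)}+\norm{z}_{L^\infty_I\E^r}\le C(\Lambda)\big(\norm{z(t_0)}_{\E^r}+\norm{F}_{Y^\sigma(I)}\big).
\]
\end{proposition}

The third recovers space-time regularity from a bound in $L^\infty\E^s$ alone.

\begin{proposition}\label{prop:uncond}
If $s>5/6$, then every solution $u\in L^\infty(I;\E^s)$ of \eqref{eq:kp} belongs to $\cX(I)$.
\end{proposition}

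\begin{proof}[Proof of Theorem \ref{thm:local}]
(a) The difference $z=u_1-u_2$ of two solutions satisfies
\[
\cL z+\partial_x\big(\tfrac12(u_1+u_2)z\big)=0 .
\]
So uniqueness in $\cX(I)$, on any interval $I$, follows from Proposition \ref{prop:diff}.

For existence, fix $\sigma$ as in Proposition \ref{prop:apriori}, then exponents $1/2<r<\sigma_1<\sigma$, then a small $\kappa$. Let $T\le1/2$ be given by that proposition. For $n'>n$, the function $z=u_{n'}-u_n=\Pi_{n'}z$ solves
\[
\cL z+\Pi_{n'}\partial_x\big(\tfrac12(u_n+u_{n'})z\big)=F:=-(\Pi_{n'}-\Pi_n)\partial_x(u_n^2)/2 .
\]
By \eqref{eq:bila} and \eqref{eq:ap}, $\norm{P_NF}_{Y(I)}\les R^2N^{-\sigma+C\kappa}$. If $n>2N$, then $P_NF$ has frequencies $|\xi|\le1/n$, so $\norm{P_NF}_{L^\infty_IL^2}\les R^2N^{5/2}/n$ by \eqref{eq:vol}. Hence $F\to0$ in $Y^{\sigma_1}(I)$ as $n\to\infty$, uniformly in $n'$. By Proposition \ref{prop:diff}, $(u_n)$ is a Cauchy sequence in $C(I;\E^r)$. By \eqref{eq:tail}, it is also one in $C(I;\E^s)$. The limit $u$ solves \eqref{eq:kp} and satisfies \eqref{eq:ap} and \eqref{eq:tail}. The conservation laws pass to the limit, since $E$ is continuous on $\E^1$.

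(b) Given $r<s$, the construction can be repeated with some $\sigma>r$, starting from $u(t_0)$ for any $t_0\in I$. The existence time is then bounded below in terms of $r,s,R$. By uniqueness, \eqref{eq:X1} and \eqref{eq:X2}, we get $\norm{u}_{X^\sigma(I)}\le C(r,s,R)$ for a small $\kappa$. Now \eqref{eq:lip} follows from Proposition \ref{prop:diff}. If $\phi_k\to\phi$ in $\E^s$, then \eqref{eq:tail} makes the high frequencies of the solutions uniformly small in $L^\infty_I\E^s$, and the low frequencies converge by \eqref{eq:lip}. This proves continuity.

(c) We show by induction on $l\le k$ that $\partial^\alpha u\in\cX(I)$ for $|\alpha|\le l$. Suppose that $l<k$ and that these derivatives lie in $X^\sigma(I)$ for some $\sigma\in(1/2,s)$ and all small $\kappa$. Let $u^h$ be the translate of $u$ by $h$ in a spatial coordinate direction. Put $z=(u^h-u)/h$ and $\bar u=(u^h+u)/2$. For $|\alpha|=l$,
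\[
\cL\partial^\alpha z+\partial_x(\bar u\,\partial^\alpha z)=-\sum_{0\ne\beta\le\alpha}\binom\alpha\beta\partial_x(\partial^\beta\bar u\;\partial^{\alpha-\beta}z).
\]
All factors on the right are bounded in $X^\sigma(I)$ uniformly in $h$. Fix $\sigma_1\in(1/2,\sigma)$. By \eqref{eq:bila}, the right side is bounded in $Y^{\sigma_1}(I)$ for small $\kappa$. Also $\partial^\alpha z(0)$ is bounded in $\E^s$. By Proposition \ref{prop:diff}, $\partial^\alpha z$ is bounded in $X^{r'}(I)$ for some $r'>1/2$. Letting $h\to0$ completes the induction. Since $\cX(I)\subset C(I;L^2)$, (c) follows.

(d) This follows from Proposition \ref{prop:uncond} and the uniqueness in (a).
\end{proof}

We turn to the proofs of the three propositions.

\begin{proof}[Proof of Proposition \ref{prop:apriori}]
Write $u=u_n$, and suppose that $\norm{u}_{X^\sigma(I)}\le\Lambda$. For large $N$, the function $w=P_{N,j}u$ solves \eqref{eq:para} with $v=P_{\le\sqrt N}u$ and
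\[
G=-\Pi_n\big(P_{N,j}\partial_x(u^2/2)-B_v^jP_{N,j}u\big).
\]
By \eqref{eq:bilb}, $\norm{G}_{Y(I)}\les T^\kappa\Lambda^2N^{-s-2\delta}$. For $N\ge N_0$ we apply Proposition \ref{prop:lin} with $\epsilon=\delta$. For $N<N_0$ we use \eqref{eq:X1} and \eqref{eq:bila}. In both cases
\begin{equation}\label{eq:apN}
N^{-\delta}\norm{P_Nu}_{X(I)}+\norm{P_Nu}_{L^\infty_IL^2}\le C\norm{P_N\phi}_2+C(\Lambda)T^\kappa N^{-s-\delta},
\end{equation}
where $C$ does not depend on $\Lambda$. We multiply by $N^s$ and take the $\ell^2$ norm to get
\[
\norm{u}_{X^\sigma(I)}+\norm{u}_{L^\infty_I\E^s}\le CR+C(\Lambda)T^\kappa .
\]
By \eqref{eq:X1} and \eqref{eq:X2}, $\norm{u}_{X^\sigma(I)}$ is comparable to $\norm{u(0)}_{\E^\sigma}+\norm{1_{[-T,T]}\cL u}_{Y^\sigma}$. Since $\cL u\in C(\R;\E^\sigma)$, this quantity is continuous in $T$, and it is at most $R$ at $T=0$. Choose $\Lambda$ to be a large multiple of $R$, and then $T$ so small that $C(\Lambda)T^\kappa\le R$. A continuity argument gives \eqref{eq:ap}, and then \eqref{eq:apN} gives \eqref{eq:tail}.
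\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:diff}]
Choose $r'$ so close to $r$ that $\delta:=r-r'\le c_{r',\sigma}/3$. Then $\sigma\ge r+2\delta$. Let $J\subset I$ be an interval and $t_1\in J$. We argue as for \eqref{eq:apN}, now with $w=P_{N,j}z$, and we use \eqref{eq:bilc} with $r'$ in place of $r$. This gives
\begin{multline*}
N^{-\delta}\norm{P_Nz}_{X(J)}+\norm{P_Nz}_{L^\infty_JL^2}\\
\les\norm{P_Nz(t_1)}_2+N^{-r-\delta}\big(\norm{F}_{Y^\sigma(I)}+C(\Lambda)|J|^\kappa\norm{z}_{X^{r'}(J)}\big).
\end{multline*}
We multiply by $N^r$ and take the $\ell^2$ norm. If $|J|$ is small in terms of $\Lambda$, the last term can be absorbed, and
\[
\norm{z}_{X^{r'}(J)}+\norm{z}_{L^\infty_J\E^r}\les\norm{z(t_1)}_{\E^r}+\norm{F}_{Y^\sigma(I)} .
\]
No derivatives are lost in the $\E^r$ norm. So the estimate can be iterated over a partition of $I$ into $C(\Lambda)$ intervals.
\end{proof}

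\begin{proof}[Proof of Proposition \ref{prop:uncond}]
Constants in this proof may depend on $u$. Each $P_Nu$ is Lipschitz from $I$ to $L^2$, and $\norm{P_Nu(t)}_2\les N^{-s}$ for all $t\in I$. Fix $\sigma$ with $5/6<\sigma<\min(s,1)$ and put
\[
\nu=2\sigma-\tfrac53,\qquad\theta=c_\sigma/10,\qquad\delta=\theta\nu/4,\qquad\epsilon=\min(\delta,s-\sigma).
\]
Let $\kappa$ be small in terms of these numbers. For $\beta>0$, let $\cH(\beta)$ be the statement
\[
\norm{P_Nu}_{X(J)}\les N^{-\sigma}\qquad\text{for all $N$ and all intervals $J\subset I$ with $|J|\le N^{-\beta}$.}
\]

We have $\E^s\subset L^q$ for $\frac1q=\frac12-\frac\sigma5$. So $u^2\in L^\infty_IL^{q/2}$, where $1<q/2<2$. By the Hausdorff--Young inequality and \eqref{eq:vol}, $\norm{P_N\partial_x(u^2)}_{L^\infty_IL^2}\les N^{7/2-2\sigma}$. Then \eqref{eq:X1} and \eqref{eq:X3} with $b'=0$ give
\begin{equation}\label{eq:start}
\norm{P_Nu}_{X(J)}\les N^{-s}+|J|^{1-\kappa}N^{7/2-2\sigma}.
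\end{equation}
Since $\frac72-\sigma<\frac83$, this proves $\cH(8/3)$.

We claim that $\cH(\beta)$ implies $\cH(\beta-\delta)$ whenever $\frac1{10}\le\beta\le\frac83$. By \eqref{eq:start}, it is enough to consider large $N$. Let $|J|\le N^{\delta-\beta}$. Since $\delta\le\beta/2$, we have $|J|\le N_1^{-\beta}$ for all $N_1\le\sqrt N$. So $v=P_{\le\sqrt N}u$ satisfies $\norm{v}_{X^{3/4}(J)}\les1$. Let $u^\flat=P_{\le N^{1+\theta}}u$. Then $v=P_{\le\sqrt N}u^\flat$, and $w=P_{N,j}u=P_{N,j}u^\flat$ solves $\cL w+B^j_vw=-G_1-G_2$ with
\[
G_1=P_{N,j}\partial_x\big((u^\flat)^2/2\big)-B_v^jP_{N,j}u^\flat,\qquad G_2=P_{N,j}\partial_x\big(u^2-(u^\flat)^2\big)/2 .
\]

To estimate $G_1$, we cut $J$ into $O(N^{\delta+3\theta})$ intervals of length at most $N^{-(1+\theta)\beta}$. By $\cH(\beta)$, the $X^\sigma$ norm of $u^\flat$ on each of them is $O(\log N)$. Thus \eqref{eq:bilb} gives
\[
\norm{G_1}_{Y(J)}\les N^{\delta+4\theta}N^{-\sigma-c_\sigma}\le N^{-\sigma-2\delta}.
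\]

The function $G_2$ is a sum, with bounded coefficients, of the terms $P_{N,j}\partial_x(P_{N_1}u\,P_{N_2}u)$ with $N_1\le N_2$ and $N_2>N^{1+\theta}$. For such a term put $N_*=\max(N,N_1)\le N_2$, and cut $J$ into $O(N^\delta(N_*/N)^\beta)$ intervals $J'$ of length at most $N_*^{-\beta}$. By $\cH(\beta)$ and \eqref{eq:X4},
\[
\norm{P_{N_1}u}_{X(J')}\les N_1^{-\sigma},\qquad\norm{P_{N_2}u}_{X(J')}\les N_2^{3\kappa}(N_2/N_*)^{\beta/2}N_2^{-\sigma}.
\]
We apply Proposition \ref{prop:dyadic}(a) on each $J'$, and note that $\min(N,N_1)^{1/2}N_1^{-\sigma}\le(N_*/N)^{-\sigma}$. The $Y(J)$ norm of the term is then at most a constant times
\[
N^{\delta-\sigma}N_2^{C\kappa}\Big(\frac{N_*}N\Big)^{\frac\beta2-\sigma}\Big(\frac{N_2}N\Big)^{\frac\beta2-1-\sigma}\le N^{\delta-\sigma}N_2^{C\kappa}\Big(\frac N{N_2}\Big)^{\nu},
\]
where we used $\beta\le8/3$ and $N\le N_*\le N_2$. Summing over $N_1$ and $N_2$, we obtain
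\[
\norm{G_2}_{Y(J)}\les N^{\delta-\sigma-\theta\nu+C\kappa}\le N^{-\sigma-2\delta}.
\]
Proposition \ref{prop:lin} now gives $\norm{w}_{X(J)}\les N^{\epsilon-s}+N^{2\epsilon-\sigma-2\delta}\les N^{-\sigma}$. This proves the claim.

After finitely many steps we arrive at $\cH(1/10)$. By \eqref{eq:X4}, $\norm{P_Nu}_{X(I)}\les N^{1/10-\sigma}$. Hence $u\in X^{2/3}(I)\subset\cX(I)$.
\end{proof}

\section{Proof of Theorem \ref{thm:global}}

Let $f\in\E^1$ be real with $\int f^3>0$, and let $f_\lambda(x,y)=f(\lambda x,\lambda^2y)$. Then
\[
\frac{\norm{f_\lambda}_{\E^1}^2}{(\int f_\lambda^3)^{2/3}}=\frac{\lambda^{-5/3}M(f)+\lambda^{1/3}\cK(f)}{(\int f^3)^{2/3}} .
\]
The numerator on the right is smallest at $\lambda^2=5M(f)/\cK(f)$, where it equals a constant times $M(f)^{1/6}\cK(f)^{5/6}$. Therefore $\cK(Q)=5M(Q)$, and $Q$ maximizes $M(f)^{-1/4}\cK(f)^{-5/4}\int f^3$. Testing \eqref{eq:Q} with $Q$ gives $\int Q^3=12M(Q)$, and so $E(Q)=M(Q)/2$. It follows that, for every real $f\in\E^1$,
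\begin{equation}\label{eq:trap}
\frac{M(f)E(f)}{M(Q)E(Q)}\ge5\,\theta(f)-4\,\theta(f)^{5/4},\qquad\text{where }\ \theta(f)=\frac{M(f)\cK(f)}{M(Q)\cK(Q)} .
\end{equation}

Let $\phi\ne0$ satisfy \eqref{eq:below}, and let $u$ be the maximal solution given by Theorem \ref{thm:local} with $s=1$. For $f=u(t)$, the left side of \eqref{eq:trap} is independent of $t$ and smaller than $1$. So $\theta(u(t))$ never equals $1$. It is continuous in $t$ and $\theta(\phi)<1$, hence $\theta(u(t))<1$ for all $t$. As the mass is conserved, $u(t)$ is bounded in $\E^1$. The existence time in Theorem \ref{thm:local} depends only on this norm, so $u$ is global. The remaining assertions follow by iterating parts (b), (c) and (d) of that theorem. \qed

\begin{remark}\label{rem:sharp}
For $0\le r\le s\le1/2$ and large $R$, the bound \eqref{eq:lip} fails for every $T>0$. This follows from the solitary wave argument of \cite{BKPSV}. The profiles $Q_c(x,y)=cQ(\sqrt c\,x,cy)$ with $c\ge1$ are bounded in $\E^{1/2}$, and $Q_c(x-ct,y)$ solves \eqref{eq:kp}. By scaling, $\norm{Q_{c'}-Q_c}_{\E^r}/\norm{Q_c}_{\E^r}\to0$ as $c'/c\to1$, uniformly in $c\ge1$. Now fix $c'/c\ne1$ and $t\ne0$, and let $c\to\infty$. The two waves have width $c^{-1/2}$ in $x$ and their centers are $|c'-c||t|$ apart. So after normalization they become orthogonal in $\E^r$, by the Riemann--Lebesgue lemma.
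\end{remark}

\end{document}
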